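\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\newcommand{\kbar}{\overline{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title{A Lefschetz theorem for degree-$d$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}

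\begin{document}

\begin{abstract}
Let $C$ be a smooth curve on an arbitrary smooth projective surface $S$ over a number field. We show that, away from a finite set, every point of $C$ of degree less than $C^2/9$ is cut out exactly by a curve on $S$. Up to degree $C^2/8$, the only further points are the fibers of finitely many maps to elliptic curves. This extends theorems of Debarre--Klassen and Smith--Vogt to irregular surfaces, and past the bound $C^2/9$, where it is new even for plane curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a nice (smooth, projective, geometrically integral) curve over a number field $k$. By a theorem of Faltings \cite{Fal94}, infinitely many degree-$d$ points on $C$ can only come from pencils, or from translates of abelian varieties in the locus $W_C^d\subset\Pic_C^d$ of effective classes. Abramovich and Harris \cite{AH91} conjectured that over $\kbar$ the smallest such $d$ is always the degree of a map to $\PP^1$ or to an elliptic curve. Debarre and Fahlaoui \cite{DF93} found counterexamples, and a classification is known only for small $d$; see \cite{KV25}.

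More is known when $C$ lies on a surface $S$. For a smooth plane curve of degree $n\geq 8$, Debarre and Klassen \cite{DK94} showed that almost all points of degree less than $n$ are cut out by lines. Smith and Vogt \cite[Theorem 2.9]{SV22} showed that if $h^1(S,\OO_S)=0$ and $C$ is ample, then $W_C^d$ contains no positive dimensional abelian translate for $d<C^2/9$. Ampleness was relaxed to $C^2>0$ in \cite{CCC26}. These results leave two problems open. The first is to describe the low degree points when $S$ is irregular, which is where the counterexamples of Debarre and Fahlaoui live; see \cite{Lev07} and \cite[Theorem 1]{SV22} for results on products of curves. The second is to describe the families which appear once $d\geq C^2/9$. Our main theorem does both, on every surface, in all degrees below $C^2/8$.

\begin{thm}\label{thm: main}
Let $S/k$ be a nice surface and let $C\subset S$ be a nice curve with $C^2>0$. There exist a finite set $\Sigma$ of closed points of $C$, and finitely many maps $f_j\colon C\to E_j$ to elliptic curves of positive rank with $C^2/9\leq\deg f_j<C^2/8$, such that every closed point $x\notin\Sigma$ of degree $d<C^2/8$ satisfies one of the following.
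\begin{enumerate}
\item\label{case: cut} There is an integral curve $N\subset S$ with $N\cdot C<6d/5$ such that $x=N\cap(C\smallsetminus\Sigma)$ as schemes.
\item\label{case: fiber} We have $x=f_j^*(e)$ for some $j$ and some $e\in E_j(k)$.
\end{enumerate}
\end{thm}

In particular, only (\ref{case: cut}) occurs when $d<C^2/9$. We prove Theorem \ref{thm: main} in Section \ref{sec: points}. Its geometric input is a classification of abelian translates. Let $P\subset\Pic_C^0$ be the image of $\Pic_S^0$.

\begin{thm}\label{thm: translates}
Let $S$ and $C$ be as above, and let $w+A\subset W_C^d$ be an abelian translate over $\kbar$ with $A\not\subset P$. Then $d\geq C^2/9$. If $d<C^2/8$, then over $\kbar$ there exist a map $f\colon C\to E$ to an elliptic curve, of degree $e$ with $C^2/9\leq e\leq d$, and an abelian translate $w'+A'\subset W_C^{d-e}$ with $A'\subset P$, such that
\[
w+A\subset f^*\Pic_E^1+\,w'+A'.
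\]
\end{thm}

Theorem \ref{thm: translates} is proved in Sections \ref{sec: series} and \ref{sec: translates}. Following \cite{AH91} and \cite{Fre94}, we add pairs of divisors in the translate to obtain linear series. We study these by the vector bundle method of Reider and Lazarsfeld \cite{Laz97}. The bound $C^2/9$ comes from running the descent of Smith and Vogt modulo $P$. The second assertion needs a different argument. A bundle of rank three produces a rational function on $S$ of small degree, depending on four points of $A$. It satisfies three functional equations, and these force the divisors to be fibers of a map.

We give three applications. The first shows that on regular surfaces the conjecture of Abramovich and Harris holds below $C^2/8$, in each degree separately and without extending $k$.

\begin{corollary}\label{cor: AH}
Suppose that $h^1(S,\OO_S)=0$ and $d<C^2/8$. If $C$ has infinitely many degree-$d$ points, then $C$ has a degree-$d$ map over $k$ to $\PP^1$ or to an elliptic curve of positive rank.
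\end{corollary}

Let $\delta(C/k)$ be the set of $d$ for which $C$ has infinitely many degree-$d$ points. The second application computes its minimum up to a bounded error.

\begin{corollary}\label{cor: min}
Let $H$ be an ample divisor on $S$, and let $m$ be the least integer such that $S$ contains infinitely many integral curves over $k$ of $H$-degree $m$. If $C$ is numerically equivalent to $nH$ and $n>9m/H^2$, then
\[
nm-\frac{m^2}{H^2}\leq\min\delta(C/k)\leq nm.
\]
\end{corollary}

The third is a form of Hilbert irreducibility with no thin set of exceptions.

\begin{corollary}\label{cor: Hilbert}
The set $\Sigma$ can be chosen so that, for every integral curve $N\subset S$ with $N^2\geq 0$ and $N\cdot C<2C^2/9$, the scheme $N\cap(C\smallsetminus\Sigma)$ is empty or integral.
\end{corollary}

In Section \ref{sec: examples} we show that the constant $1/9$ is sharp, and that case (\ref{case: fiber}) occurs with $d=(C^2-1)/8$ for smooth plane curves of every odd degree at least $3$. We do not know whether $1/8$ is optimal; see Remark \ref{rem: limit}.

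\section{Linear series on a curve in a surface}\label{sec: series}

From now on $S$ and $C$ are as in Theorem \ref{thm: main}. In this section we work over any extension $F/k$ which embeds in $\mathbb{C}$.

\subsection{Conventions and preliminaries}

For a divisor or line bundle $M$ on $S$, and a divisor or line bundle $D$ on $C$, put
\[
\nm{M}=\frac{M\cdot C}{C^2}\qquad\text{and}\qquad\nm{D}=\frac{\deg D}{C^2}.
\]
Since $C$ is nef, an effective divisor $M$ has $\nm{M}\geq 0$, and it does not contain $C$ if $\nm{M}<1$.

\begin{lem}\label{lem: basics}
Let $M$ and $N$ be divisors on $S$.
\begin{enumerate}
\item\label{basic: Hodge} We have $M^2\leq\nm{M}^2C^2$. If $M$ and $N$ are effective with $M^2\geq0$ and $N^2\geq 0$, then $M\cdot N\leq 2\nm{M}\,(N\cdot C)$.
\item\label{basic: Bezout} Suppose that $M$ and $N$ are effective, have no common component, and do not contain $C$. If $0\leq D\leq M|_C$ and $D\leq N|_C$, then $\deg D\leq M\cdot N$.
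\item\label{basic: Pic} The restriction map $\Pic_S^0\to\Pic_C^0$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
Write $M\equiv\nm{M}C+M_0$ and $N\equiv\nm{N}C+N_0$. By the Hodge index theorem, the intersection form is negative definite on $C^\perp$. This gives the first inequality of (\ref{basic: Hodge}). If $M^2\geq 0$, then $-M_0^2\leq\nm{M}^2C^2$, and likewise for $N$. The second inequality follows from Cauchy--Schwarz on $C^\perp$.

For (\ref{basic: Bezout}), note that $D$ is a closed subscheme of $M\cap N$.

For (\ref{basic: Pic}), let $\alpha$ be a geometric point of $\Pic_S^0$ with $\alpha|_C$ trivial. Since $C$ is nef and big, Ramanujam's vanishing theorem gives $H^1(S,\alpha(-C))=0$. So $\alpha$ has a nonzero section, and is trivial.
\end{proof}

\subsection{Extending sections}

We use slope stability with respect to the nef class $C$. Every torsion-free sheaf on $S$ has a unique Harder--Narasimhan filtration, and a semistable sheaf $\mathcal{G}$ of rank $r$ satisfies Bogomolov's inequality $2r\ch_2(\mathcal{G})\leq c_1(\mathcal{G})^2$; see \cite[\S2 and \S5]{GKP16}. By uniqueness, the filtration descends from $\overline{F}$ to $F$.

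For $r=2$ and trivial $\alpha_i$, the next lemma is essentially due to Reider; see \cite[Proposition 2.5]{SV22}.

\begin{lem}\label{lem: extension}
Let $\LL$ be a line bundle on $C$ with $\nm{\LL}<1/4$. Let $r\in\{2,3\}$, let $\alpha_1,\ldots,\alpha_r$ be numerically trivial line bundles on $S$, and let $s_i\colon\alpha_i|_C\to\LL$ be maps with no common zero.
\begin{enumerate}
\item\label{ext: one} There exist a line bundle $\MM$ on $S$, maps $\tilde s_i\colon\alpha_i\to\MM$ with finitely many common zeros, an effective divisor $B$ on $C$, and an isomorphism $\LL(B)\simeq\MM|_C$ taking $s_i$ to $\tilde s_i|_C$. The number $\mu=\nm{\MM}$ satisfies
\[
\mu<1/2\qquad\text{and}\qquad\mu(1-\mu)\leq\nm{\LL}.
\]
\item\label{ext: two} Suppose that $r=3$ and that the $\alpha_i$ are trivial. There exists $\lambda\in[0,\mu/2]$ with
\[
\lambda(\mu-\lambda)+\mu(1-\mu)\leq\nm{\LL}
\]
and with the following property. If $\lambda<\mu/2$, then there are a line bundle $\mathcal{T}$ on $S$ with $\nm{\mathcal{T}}=\lambda$ and sections $t_1,t_2,t_3$ of $\mathcal{T}$, not all zero, such that $\sum_i t_i|_C\,s_i=0$.
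\end{enumerate}
The construction of $\MM$ and the $\tilde s_i$ is canonical.
\end{lem}
\begin{proof}
Let $\mathcal{V}=\bigoplus_i\alpha_i$, which is semistable of slope $0$. Let $\mathcal{F}$ be the kernel of the surjection $\mathcal{V}\to\LL$. It is locally free, with $c_1(\mathcal{F})\equiv-C$ and $\ch_2(\mathcal{F})=C^2/2-\deg\LL$.

List the Harder--Narasimhan slopes of $\mathcal{F}$, repeated according to rank, as $-\lambda_1C^2\geq\dots\geq-\lambda_rC^2$. Then $\lambda_1\geq0$ and $\sum_i\lambda_i=1$. Applying Bogomolov's inequality and Lemma \ref{lem: basics}(\ref{basic: Hodge}) to each graded piece gives $2\ch_2(\mathcal{F})\leq C^2\sum_i\lambda_i^2$. Thus
\begin{equation}\label{eq: Bogomolov}
\sum_i\lambda_i^2\geq1-2\nm{\LL},\qquad\text{or equivalently}\qquad\sum_{i<j}\lambda_i\lambda_j\leq\nm{\LL}.
\end{equation}
In particular $\lambda_r\geq\sum_i\lambda_i^2>1/2$, so the last graded piece has rank one. Write it as $\mathcal{F}/\mathcal{K}$. Put $\mu=1-\lambda_r$ and $\lambda=\lambda_1$. The inequalities in the lemma now follow from \eqref{eq: Bogomolov}.

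Let $\mathcal{K}'$ be the saturation of $\mathcal{K}$ in $\mathcal{V}$. Since $\mathcal{F}/\mathcal{K}$ is torsion-free, $\mathcal{K}'/\mathcal{K}$ embeds in $\LL$. If it were nonzero, then $\nm{\det\mathcal{K}'}=1-\mu>0$, contradicting the semistability of $\mathcal{V}$. So $\mathcal{V}/\mathcal{K}$ is torsion-free of rank one. Its double dual $\MM$ has $\nm{\MM}=\mu$, and the induced maps $\tilde s_i\colon\alpha_i\to\MM$ have finitely many common zeros.

The surjection $\mathcal{V}/\mathcal{K}\to\LL$ identifies $\MM|_C$ with $\LL$ at the generic point of $C$. Its inverse is a rational map $\beta\colon\LL\dashrightarrow\MM|_C$ with $\beta s_i=\tilde s_i|_C$. As the $s_i$ generate $\LL$, the map $\beta$ is regular. Taking $B=\dv\beta$ proves (\ref{ext: one}).

In (\ref{ext: two}), the condition $\lambda<\mu/2$ says that $\lambda_1<\lambda_2$. The first step of the filtration is then a saturated subsheaf of rank one, hence a line bundle $\mathcal{T}^{-1}$. The inclusion $\mathcal{T}^{-1}\subset\mathcal{F}\subset\OO_S^{\oplus3}$ gives the sections $t_i$.
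\end{proof}

\section{Abelian translates of low degree}\label{sec: translates}

In this section we work over $\kbar$. We study a family of divisors through its generic member.

\subsection{Exotic divisors}

For an abelian variety $A$, let $F_A$ be its function field. The class of a divisor $D$ on $C_{F_A}$ is a rational map $A\dashrightarrow\Pic_C$. It extends to a morphism $[D]\colon A\to\Pic_C$ which is a translate of a homomorphism.

\begin{definition}
The divisor $D$ is \textit{exotic} if the image of $[D]$ is not contained in a coset of $P$.
\end{definition}

The non-exotic divisors form a group. It contains the constant divisors. It also contains every divisor whose class is restricted from $S_{F_A}$, because an $F_A$-point of $\Pic_S$ lies in a single connected component. The two results of this section are the following.

\begin{proposition}\label{prop: ninth}
Every effective exotic divisor $D$ satisfies $\nm{D}\geq1/9$.
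\end{proposition}

\begin{proposition}\label{prop: eighth}
Let $D$ be an exotic closed point of $C_{F_A}$ with $\nm{D}<1/8$. There exist an elliptic curve $E$, a surjective homomorphism $q\colon A\to E$, and a map $f\colon C\to E$ such that $D=f^*(q)$, where $q$ is viewed as a point of $E(F_A)$.
\end{proposition}

We fix notation for both proofs. Let $D$ be an exotic closed point of $C_{F_A}$. For a surjective homomorphism $b\colon Q\to A$ of abelian varieties, let $D_b$ be the base change of $D$ to $F_Q$ along $b$. It is exotic, and it is again a closed point if $\ker b$ is connected.

If $(b,b')\colon Q\to A^2$ is surjective, then $D_b+D_{b'}$ is exotic, and $D_b$ and $D_{b'}$ are disjoint. Indeed, a common geometric point would be algebraic over two algebraically independent extensions of $\kbar$. It would then be a $\kbar$-point, and $D$ would be constant.

Finally, put
\[
G=\{(a,a',b_1,b_2,b_3,b_4)\in A^6\mid a+a'=b_1+b_2=b_3+b_4\}.
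\]
We view the six coordinates as homomorphisms $G\to A$. Any two of them give a surjection onto $A^2$, and $(a,b_1,b_2,b_3)$ is an isomorphism $G\simeq A^4$. Since $[D]$ is a translate of a homomorphism, the three divisors
\begin{equation}\label{eq: three divisors}
D_{b_1}+D_{b_2},\qquad D_{b_3}+D_{b_4},\qquad D_a+D_{a'}
\end{equation}
on $C_{F_G}$ are linearly equivalent. They are exotic and pairwise disjoint. Let $\LL$ be their common line bundle, and let $s_1,s_2,s_3$ be sections of $\LL$ defining them, in this order.

\begin{proof}[Proof of Proposition \ref{prop: ninth}]
Choose $A$ and an effective exotic divisor $D$ of least possible degree. Some component of $D$ is exotic, so $D$ is a closed point. Suppose that $\nm{D}<1/9$, and apply Lemma \ref{lem: extension}(\ref{ext: one}) to $s_1,s_2$ over $F_G$. Since $\mu(1-\mu)\leq2\nm{D}<2/9$, we have $\mu<1/3$, and then $\mu\leq2\nm{D}/(1-\mu)<3\nm{D}$. The effective divisor $B$ has class $\MM|_C\otimes\LL^{-1}$, so it is exotic. But $\nm{B}=\mu-2\nm{D}<\nm{D}$, a contradiction.
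\end{proof}

\subsection{Small functions}

For the rest of the proof of Proposition \ref{prop: eighth}, let $D$ be an exotic closed point with $\nm{D}<1/8$. If $D$ were a fiber of a map, then $s_1/s_2$ would be constant on $D_a$. We first show that on $D_a$ it at least agrees with a function on $S$ of small degree.

\begin{definition}
A rational function on $S_{F_Q}$ is \textit{small} if it is a quotient of two nonzero sections of a line bundle $\mathcal{T}$ with $\nm{\mathcal{T}}<2/27$.
\end{definition}

\begin{lem}\label{lem: rigidity}
Let $b\colon Q\to A$ be surjective with connected kernel.
\begin{enumerate}
\item\label{rig: one} If $\mathcal{N}$ is a line bundle on $S_{F_Q}$ with $\nm{\mathcal{N}}<2/9$, then no nonzero section of $\mathcal{N}$ vanishes at $D_b$.
\item\label{rig: two} Every small function is a unit at $D_b$. If a product of at most three small functions takes the value $1$ at $D_b$, then it is identically $1$.
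\end{enumerate}
\end{lem}
\begin{proof}
A nonzero section $t$ of $\mathcal{N}$ does not vanish on $C$. If it vanishes at $D_b$, then both $D_b$ and $\dv(t|_C)-D_b$ are effective and exotic. Proposition \ref{prop: ninth} then gives $\nm{\mathcal{N}}\geq2/9$. This proves (\ref{rig: one}), and hence the first claim of (\ref{rig: two}).

A product of at most three small functions is a quotient $t/t'$ of sections of a line bundle $\mathcal{N}$ as in (\ref{rig: one}). The second claim follows by applying (\ref{rig: one}) to $t-t'$.
\end{proof}

Fix $p\in C(\kbar)$. For surjections $c_1,\ldots,c_4\colon Q\to A$ with $c_1+c_2=c_3+c_4$, let $\phi(c_1,c_2;c_3,c_4)$ be the rational function on $C_{F_Q}$ with divisor $D_{c_1}+D_{c_2}-D_{c_3}-D_{c_4}$ and value $1$ at $p$. Write $\phi=\phi(b_1,b_2;b_3,b_4)$, and scale $s_1$ so that $\phi=s_1/s_2$.

\begin{lem}\label{lem: rho}
There is a small function $\rho$ on $S_{F_G}$ which agrees with $\phi$ at $D_a$ and at $D_{a'}$.
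\end{lem}
\begin{proof}
We have $2/9\leq\nm{\LL}<1/4$. Apply Lemma \ref{lem: extension} to $s_1,s_2,s_3$. The divisor $B$ is again exotic, so $\mu-\nm{\LL}\geq1/9$ by Proposition \ref{prop: ninth}. Hence $1/3\leq\mu<1/2$ and
\begin{equation}\label{eq: lambda}
\lambda(\mu-\lambda)\leq\nm{\LL}-\mu(1-\mu)\leq\min\left\{\mu^2-\tfrac19,\ \left(\tfrac12-\mu\right)^2\right\}.
\end{equation}

We claim that $\lambda<2/27$. Otherwise, since $\lambda\leq\mu/2$, the left side of \eqref{eq: lambda} is at least $g(\mu)=\frac{2}{27}\left(\mu-\frac{2}{27}\right)$. At $\mu=13/36$, both terms of the minimum equal $25/1296$, while $g(\mu)=31/1458$ is larger. The difference $g(\mu)-(\mu^2-\frac19)$ is decreasing on $[\frac13,\frac{13}{36}]$, and $g(\mu)-(\frac12-\mu)^2$ is increasing on $[\frac{13}{36},\frac12]$. So $g(\mu)$ exceeds the minimum throughout, which contradicts \eqref{eq: lambda}.

Thus $\lambda<2/27<\mu/2$, and Lemma \ref{lem: extension}(\ref{ext: two}) gives a relation $t_1s_1+t_2s_2+t_3s_3=0$ on $C$. At $D_a$ and $D_{a'}$, the section $s_3$ vanishes, while $s_1$ and $s_2$ do not. Suppose that one of $t_1,t_2$ is zero. The other then vanishes at $D_a$, so it is zero by Lemma \ref{lem: rigidity}. Hence $t_3|_C=0$ and $t_3=0$, a contradiction. We may therefore take $\rho=-t_2/t_1$.
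\end{proof}

\subsection{The divisor of $\rho$}

We now view $\rho$ as a rational function on $S\times G$. For a homomorphism $b\colon G\to A$, we also write $b$ for the induced map $S\times G\to S\times A$.

\begin{lem}\label{lem: divisor}
Every component of $\dv\rho$ is the pullback of a prime divisor on $S\times A$ along $b_i$ or along $b_i-a$, for some $1\leq i\leq4$.
\end{lem}
\begin{proof}
Suppose that $c,c_1,\ldots,c_4\colon Q\to A$ are the $a,b_1,\ldots,b_4$ coordinates of a surjection $Q\to G$. Let $\rho(c;c_1,c_2;c_3,c_4)$ be the pullback of $\rho$. It is small, and it agrees with $\phi(c_1,c_2;c_3,c_4)$ at $D_c$ and at $D_{c_1+c_2-c}$. Let $u$ be the last coordinate of $G\times A$, and put $v=b_1+b_2-u$ and $v'=u-b_1+b_3$. We claim that
\begin{align}
\rho&=\rho(a';b_1,b_2;b_3,b_4),\label{eq: swap}\\
\rho&=\rho(a;b_1,b_2;u,v)\,\rho(a;u,v;b_3,b_4),\label{eq: cocycle one}\\
\rho&=\rho(a;b_1,v';b_3,u)\,\rho(a;u,b_2;v',b_4),\label{eq: cocycle two}
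\end{align}
where the last two equations are on $S\times G\times A$. Indeed, the corresponding identities between the functions $\phi$ hold, since both sides have the same divisor and the value $1$ at $p$. So the two sides of each equation agree at $D_a$, and the claim follows from Lemma \ref{lem: rigidity}(\ref{rig: two}).

Define connected subgroups of $G$ by
\[
H_{ij}=\{a=b_i=b_j=0\},\qquad H_i=\{a=b_i=0\},\qquad H_i'=\{a'=b_i=0\}.
\]
Let $\Gamma$ be a component of $\dv\rho$. Then $\Gamma\times A$ is a component of the divisor of one of the two factors on the right of \eqref{eq: cocycle one}. These factors are invariant under $H_{12}\times0$ and $H_{34}\times0$, respectively. As these groups are connected, $\Gamma$ is invariant under $H_{12}$ or $H_{34}$. In the same way, \eqref{eq: cocycle two} shows that $\Gamma$ is invariant under $H_{13}$ or $H_{24}$; here we use that $v'=u+b_2-b_4$.

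In each of the four cases, the two subgroups have one index $i$ in common, and they generate $H_i$. So every component of $\dv\rho$ is invariant under some $H_i$. By \eqref{eq: swap}, it is also invariant under some $H_j'$. We have
\[
H_i+H_j'=
\begin{cases}
\ker b_i&\text{if }j=i,\\
\ker(b_i-a)&\text{if }\{i,j\}=\{1,2\}\text{ or }\{3,4\},\\
G&\text{otherwise.}
\end{cases}
\]
To check this, we may assume by symmetry that $i=1$ and $j\leq3$, and use the coordinates $(a,a',b_1,b_3)$ on $G$. Then $G/H_1$ has coordinates $(a,b_1)$. The images of $H_1'$, $H_2'$ and $H_3'$ in it are $\{b_1=0\}$, $\{b_1=a\}$ and everything.

Hence $\Gamma$ is invariant under $\ker b_i$ or $\ker(b_i-a)$. Both maps are split surjections, so $\Gamma$ is a pullback along one of them.
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Proposition \ref{prop: eighth}]
Let $Z\subset C\times A$ be the closure of $D$. It is a prime divisor dominating both factors. For a divisor $U$ on $C\times A$ or $S\times A$ and a point $x$ of $C$, let $U_x$ be the restriction of $U$ to $x\times A$. Put $(\epsilon_1,\ldots,\epsilon_4)=(1,1,-1,-1)$. On $C\times G$ we have
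\begin{equation}\label{eq: div phi}
\dv\phi=\sum_i\epsilon_i\,b_i^*(Z-C\times Z_p),
\end{equation}
because the difference of the two sides is pulled back from $G$ and restricts to zero on $p\times G$. Sorting the components of $\dv\rho$ by Lemma \ref{lem: divisor}, we may write
\begin{equation}\label{eq: div rho}
\dv\rho=\sum_i\bigl(b_i^*U_i+(b_i-a)^*V_i\bigr),
\end{equation}
where $U_i$ and $V_i$ are divisors on $S\times A$ and no two of the eight terms share a component.

The closed point $D_a$ is the generic point of $Z\times A^3\subset S\times G$. There $\rho$ and $\phi$ are units with the same value. In particular, no divisor appearing in \eqref{eq: div rho} contains $Z\times A^3$, so $C\times A$ is not a component of any $U_i$ or $V_i$. Let $L$ be the function field of $Z$, and let $(x,z)\in C(L)\times A(L)$ be the generic point. Pulling back \eqref{eq: div phi} and \eqref{eq: div rho} to $(x,z)\times A^3$ gives
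\[
\sum_i\epsilon_i\,b_i^*(Z_x-Z_p)=\sum_ib_i^*\bigl(U_{i,x}+\tau_z(V_{i,x})\bigr)
\]
on $A^3_L$, where $\tau_z$ is translation by $z$. Pullbacks along different $b_i$ have no common component, since any two of the $b_i$ give a surjection onto $A^2$. Taking $i=1$, we obtain
\begin{equation}\label{eq: translate}
\tau_z(V_{1,x})=Y,\qquad\text{where}\qquad Y=Z_x-Z_p-U_{1,x}.
\end{equation}

Now $x$ is the generic point of $C$. The divisors $V_{1,x}$ and $Y$ are defined over $\kbar(C)$, and $z$ is the generic point of the integral $\kbar(C)$-variety $Z_x$. As \eqref{eq: translate} is a closed condition on $z$, it holds for every geometric point of $Z_x$. Therefore, over an algebraic closure of $\kbar(C)$, the divisor $Z_x$ lies in one coset of the stabilizer $H$ of $Y$. Like every closed subgroup of $A$, the group $H$ is the closure of its torsion points, so it is defined over $\kbar$.

Suppose that $Y=0$. Then $Z-C\times Z_p-U_1|_{C\times A}$ is a combination of fibers of $C\times A\to C$. Passing to the generic point of $A$, we find that $D$ is the sum of a constant divisor and the restriction of a divisor on $S_{F_A}$. This is impossible, as $D$ is exotic. So $Y\neq0$, and hence $H\neq A$.

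Since $Z_x$ is a divisor, the identity component $H^0$ has codimension one, and the geometric components of $Z_x$ are cosets of $H^0$. Let $H^+=\{h\in H\mid\tau_h(Z)=Z\}$, which contains $H^0$. Any two geometric components of $Z_x$ differ by some $h\in H(\kbar)$. The prime divisors $Z$ and $\tau_h(Z)$ then share a component of their geometric generic fibers over $C$, so they are equal and $h\in H^+$. Thus $Z_x$ is a single coset of $H^+$.

Let $q\colon A\to E=A/H^+$ be the quotient map. The point $q(Z_x)\in E(\kbar(C))$ defines a map $f\colon C\to E$, and $Z$ is the preimage of its graph. This says that $D=f^*(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: translates}]
The generic point of $w+A$ is the class of an effective divisor $D$ on $C_{F_A}$. It is exotic, so $d\geq C^2/9$ by Proposition \ref{prop: ninth}. Suppose that $d<C^2/8$. Write $D=D_1+D'$, where $D_1$ is an exotic closed point and $D'$ is effective. Then $\nm{D'}<1/8-1/9$, so $D'$ is not exotic. Apply Proposition \ref{prop: eighth} to $D_1$, and let $w'+A'$ be the image of $[D']$.
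\end{proof}

\section{Points of low degree}\label{sec: points}

We return to the number field $k$.

\subsection{Mobile points}

\begin{definition}
A closed point $x\in C$ is \textit{mobile} if there is an effective divisor $x'\neq x$ over $k$ with $[x-x']\in P(k)$.
\end{definition}

Such an $x'$ has the same degree as $x$, so it is disjoint from $x$. We treat the pair $(x,x')$ as a pencil twisted by a line bundle on $S$.

\begin{lem}\label{lem: mobile}
Let $x$ be a mobile point with $\nm{x}<1/8$. There is a nef effective divisor $M_x$ on $S$, defined over $k$, with $M_x|_C\geq x$, such that $\mu=\nm{M_x}$ satisfies
\[
\mu(1-\mu)\leq\nm{x},\qquad\mu<\tfrac16,\qquad\mu<\tfrac65\nm{x}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem: basics}(\ref{basic: Pic}), there is a unique $\alpha\in\Pic_S^0(\kbar)$ with $\alpha|_C\simeq\OO_C(x-x')$. Over $\kbar$, apply Lemma \ref{lem: extension}(\ref{ext: one}) to maps $s_1\colon\OO_C\to\OO_C(x)$ and $s_2\colon\alpha|_C\to\OO_C(x)$ with divisors $x$ and $x'$. Put $M_x=\dv\tilde s_1$, so that $M_x|_C=x+B$.

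The divisor $M_x$ is numerically equivalent to $\dv\tilde s_2$ and shares no component with it, so it is nef. The triple $(\alpha,s_1,s_2)$ is determined up to isomorphism by $x$ and $x'$. Hence $M_x$ is Galois invariant, and descends to $k$. Finally, $\mu<1/2$ and $\mu(1-\mu)\leq\nm{x}<5/36$. These give the other two inequalities.
\end{proof}

\begin{lem}\label{lem: immobile}
There are finitely many maps $f_j\colon C\to E_j$ to elliptic curves of positive rank, with $C^2/9\leq\deg f_j<C^2/8$, such that all but finitely many non-mobile points $x$ with $\nm{x}<1/8$ are fibers of some $f_j$ over rational points.
\end{lem}
\begin{proof}
Fix $d<C^2/8$. Non-mobile points have $h^0(C,x)=1$, and lie in pairwise distinct cosets of $P$. Let $X\subset W_C^d$ be a positive dimensional component of the Zariski closure of the classes of the non-mobile degree-$d$ points. Faltings's theorem \cite{Fal94} states that an irreducible closed subvariety of an abelian variety with dense $k$-points is a translate of an abelian subvariety. So $X=w+A$ with $w\in X(k)$ and $A(k)$ dense in $A$. As $X$ meets several cosets of $P$, we have $A\not\subset P$.

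Let $X^\circ\subset X$ be the dense open set where $h^0=1$. The map $\Sym^d_C\to W_C^d$ is an isomorphism over the locus $h^0=1$, so we obtain a relative effective divisor $Z\subset C\times X^\circ$ over $k$. Let $D$ be its generic fiber over $\kbar(X)=F_A$. As in the proof of Theorem \ref{thm: translates}, $D=D_1+D'$, where $D_1$ is an exotic closed point and $\nm{D'}<1/9$. No component of $D'$ is exotic, by Proposition \ref{prop: ninth}.

The group $\Gal(\kbar/k)$ preserves $P$ and $D$, so it fixes $D_1$. After shrinking $X^\circ$, we therefore have $Z=Z_1+Z'$, a sum of relative effective divisors over $k$ with generic fibers $D_1$ and $D'$. Some fiber of $Z$ over $X^\circ(k)$ is a closed point, so $Z'=0$.

Proposition \ref{prop: eighth} now gives $D=f^*(q)$. Since $[D]\colon A\to X$ is injective, $q$ is an isomorphism. Thus $X$ is an elliptic curve of positive rank, and the closure of $Z$ is the graph of a map $C\to X$ of degree $d\geq C^2/9$. This map is defined over $k$ because $Z$ is. Every non-mobile point with class in $X^\circ$ is one of its fibers. The lemma follows, as there are finitely many $d$ and $X$, and each $X\smallsetminus X^\circ$ is finite.
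\end{proof}

\subsection{Proof of the main theorem}

Let $\Sigma$ be the set of non-mobile points $x$ with $\nm{x}<1/8$ which are not fibers of any $f_j$ over a rational point. It is finite by Lemma \ref{lem: immobile}. Note that every point $y\notin\Sigma$ with $\nm{y}<1/9$ is mobile.

\begin{lem}\label{lem: exact}
Let $x$ be a mobile point with $\nm{x}<1/8$, and let $N$ be an integral component of $M_x$ containing $x$. Then $N\cap(C\smallsetminus\Sigma)=x$.
\end{lem}
\begin{proof}
Write $N|_C=x+R$. Then $\nm{R}\leq\nm{M_x}-\nm{x}<\nm{x}/5$. Suppose that $R$ contains a closed point $y\notin\Sigma$. Then $y$ is mobile, and $\nm{M_y}<\frac65\nm{y}<\nm{N}$. So $N$ is not a component of $M_y$. By Lemma \ref{lem: basics} and the nefness of $M_x$ and $M_y$,
\[
\deg y\leq N\cdot M_y\leq M_x\cdot M_y\leq2\nm{M_x}\,(M_y\cdot C)<\tfrac13\cdot\tfrac65\deg y.
\]
This is a contradiction, so $R$ is supported on $\Sigma$.
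\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $x\notin\Sigma$ satisfy $\nm{x}<1/8$. If $x$ is not mobile, then (\ref{case: fiber}) holds by the definition of $\Sigma$. If $x$ is mobile, then (\ref{case: cut}) holds by Lemmas \ref{lem: mobile} and \ref{lem: exact}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor: AH}]
Here $P=0$. A mobile degree-$d$ point $x$ is thus linearly equivalent to a disjoint effective divisor $x'$, and this gives a degree-$d$ map to $\PP^1$. If no degree-$d$ point is mobile, apply Lemma \ref{lem: immobile}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: min}]
Put $\nu=m/(nH^2)<1/9$. Curves of $H$-degree $m$ have $\nm{N}=\nu$ and lie in finitely many numerical classes. So one such class contains infinitely many integral curves. Any two of them, $N\neq N'$, satisfy $N\cdot N'=N^2\leq\nu\,(N\cdot C)<N\cdot C$. By Lemma \ref{lem: basics}(\ref{basic: Bezout}), $N|_C\neq N'|_C$. Hence $C$ has infinitely many effective divisors of degree $nm$, and $d=\min\delta(C/k)$ is at most $nm$.

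In particular $d<C^2/9$, so infinitely many degree-$d$ points $x$ are mobile. Lemma \ref{lem: exact} attaches to them infinitely many distinct integral curves $N\leq M_x$. One of these has $H$-degree at least $m$, so that $\nu\leq\nm{M_x}<1/6$. Lemma \ref{lem: mobile} gives $d\geq\nu(1-\nu)C^2=nm-m^2/H^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Hilbert}]
Suppose that $N\cap(C\smallsetminus\Sigma)$ is neither empty nor integral. It then contains a point $x$ with $\nm{x}\leq\nm{N}/2<1/9$, and $x$ is mobile. By Lemma \ref{lem: exact}, $N$ is not a component of $M_x$. Lemma \ref{lem: basics} gives
\[
\deg x\leq N\cdot M_x\leq2\nm{N}\,(M_x\cdot C)<\tfrac49\cdot\tfrac65\deg x,
\]
a contradiction.
\end{proof}

\section{Plane curves covering elliptic curves}\label{sec: examples}

In this section $S=\PP^2$. We show that case (\ref{case: fiber}) of Theorem \ref{thm: main} is needed at both ends of its range.

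\subsection{Fibers of a low degree map}

\begin{lem}\label{lem: fibers}
Let $C$ be a smooth plane curve, and let $f\colon C\to E$ be a nonconstant map of degree less than $C^2/8$ to an elliptic curve of positive rank. All but finitely many fibers of $f$ over $E(k)$ are closed points which do not satisfy Theorem \ref{thm: main}(\ref{case: cut}).
\end{lem}
\begin{proof}
A point satisfying (\ref{case: cut}) has the form $N|_C-R$, where $N$ has bounded degree and $R$ is effective and supported on $\Sigma$. These points lie in finitely many divisor classes. The fibers of $f$ are disjoint, and each class contains only finitely many of them. So all but finitely many fibers avoid $\Sigma$ and are not sums of points satisfying (\ref{case: cut}). Each such fiber contains a closed point which is a fiber of some $f_j$.

If infinitely many fibers of $f_j$ are contracted by $f$, then $f$ factors through $f_j$. Since $\deg f<2\deg f_j$, the two maps then have the same fibers.
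\end{proof}

Let $E$ be a smooth plane cubic $\Phi=0$ of positive rank which meets each coordinate line in three distinct points, none of them a coordinate point. The curve $\Phi(X^n,Y^n,Z^n)=0$ is smooth of degree $3n$, and it maps to $E$ with degree $n^2=C^2/9$. By Lemma \ref{lem: fibers}, the constant $1/9$ cannot be increased in Theorem \ref{thm: main}. The translate $f^*\Pic^1_E$ shows the same for Theorem \ref{thm: translates}.

\subsection{Sections of secant hypersurfaces}

\begin{proposition}\label{prop: secant}
Let $E/k$ be an elliptic curve and let $s\geq1$. There is a smooth plane curve $C/k$ of degree $2s+1$ with a map to $E$ of degree $s(s+1)/2=(C^2-1)/8$.
\end{proposition}
\begin{proof}
Embed $E$ in $\PP^{2s}$ by a complete linear system of degree $2s+1$. Let $\Sec^rE$ be the union of the spans $\langle\Delta\rangle$ of the effective degree-$r$ divisors $\Delta$. By \cite[Theorem 9.1]{Fis}, $\Sec^sE$ is a hypersurface of degree $2s+1$. Its singular locus is $\Sec^{s-1}E$, which has codimension $3$ in $\PP^{2s}$ or is empty. A general plane over $k$ therefore meets $\Sec^sE$ in a smooth curve $C$ of degree $2s+1$ contained in the smooth locus.

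Effective divisors of degree at most $2s$ impose independent conditions on hyperplanes. So a point of the smooth locus lies on $\langle\Delta\rangle$ for a unique $\Delta$ of degree $s$. By Zariski's main theorem, sending the point to $[\Delta]$ defines a morphism from the smooth locus to $\Pic_E^s\simeq E$. Let $f$ be its restriction to $C$.

The degree of $f$ is the degree of $\bigcup_{\Delta\in|\mathcal{N}|}\langle\Delta\rangle$ for general $\mathcal{N}\in\Pic^s_E$. This variety is the birational image of the incidence variety in $|\mathcal{N}|\times\PP^{2s}=\PP^{s-1}\times\PP^{2s}$. The latter is a complete intersection of $h^0(E,\mathcal{N}^{-1}(1))=s+1$ divisors of bidegree $(1,1)$. Hence $\deg f$ is the coefficient of $h_1^{s-1}h_2^2$ in $(h_1+h_2)^{s+1}$, which is $s(s+1)/2$.
\end{proof}

Take $s=3$ and $E$ of positive rank. Lemma \ref{lem: fibers} then gives smooth plane septics whose degree-$6$ points fill infinitely many divisor classes. So \cite[Theorem 2]{DK94} does not extend to all curves of degree $7$.

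\begin{remark}\label{rem: limit}
The constant $1/8$ in Theorem \ref{thm: translates} cannot be replaced by any number larger than $1/6$. Indeed, a genus-$2$ curve with geometrically simple Jacobian embeds in $\PP^1\times\PP^1$ over a finite extension with bidegree $(2,3)$. It has $C^2=12$ and $W_C^2=\Pic_C^2$, and it covers no elliptic curve.
\end{remark}

\end{document}
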